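# Murphy's law for deformations of smooth toric threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every singularity type of finite type over $\mathbb Z$ occurs on the versal deformation space of a smooth projective toric threefold, arbitrarily close to the toric point. Over $\mathbb C$ the same holds for smooth projective toric varieties of Picard number four, and for isolated toric singularities of dimension four. At the toric point itself, we realize every system of integral multilinear equations exactly as the deformation space of a smooth projective toric variety.

## 1. Introduction

Two pointed schemes, or analytic germs, have the same *singularity type* if they are joined by a chain of smooth pointed morphisms. A class of spaces satisfies *Murphy's law* if every singularity type of finite type over $\mathbb Z$ appears on one of them (Vakil [V]).

The following is known about deformations of a smooth complete toric variety $X$ in characteristic zero.

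- $X$ is unobstructed if it is a surface (Ilten [I]) or has Picard number at most two (Ilten–Robins [IR]).
- $H^1(X,T_X)$ is spanned by the classes of families over $\mathbb A^1$ (Ilten–Vollmert [IV]).
- Ilten and Turo [IT] computed the cup product and found an obstructed threefold. They asked whether the deformation space is always cut out by quadrics.
- Ilten and Robins [IR] gave a combinatorial procedure for computing the deformation space. They found threefolds with a cubic first obstruction, with a generically non-reduced component, and with components of very different dimensions.

By [IV], the germ of the deformation space *at its origin* is never a fat point. For this reason both [IT] and [IR] state that toric varieties escape Murphy's law. The first paper hopes for a complete description of these spaces, and the second poses the problem of determining which spaces occur.

The restriction at the origin is correct. We show that it does not extend to any neighbourhood of the origin.

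A *cone* will mean the spectrum of a finitely generated $\mathbb N$-graded ring whose degree zero part is the ground ring. Its $\mathbb G_m$-action contracts it to its vertex.

**Theorem A.** *Let $Y$ be a scheme of finite type over $\mathbb Z$ and let $y\in Y$. There are a cone $W$ over $\mathbb Z$ and a smooth projective family of threefolds $\mathcal X\to W$ such that:*

1. *the family is versal at every geometric point of $W$;*
2. *the geometric fibres over the vertex are toric, and the fibres along each $\mathbb G_m$-orbit are isomorphic;*
3. *an open subscheme $W^\circ\subset W$ has a smooth morphism to $Y$ whose image contains $y$.*

**Corollary 1.** *Let $Y$ be of finite type over $\mathbb Z$ and let $y\in Y(\mathbb C)$. In each dimension $\ge3$ there is a smooth projective complex toric variety whose Kuranishi space has the singularity type of $(Y_{\mathbb C},y)$ at points arbitrarily close to the origin. The same holds for the versal base space of some isolated toric singularity of dimension four.*

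This determines the singularity types found on Kuranishi spaces of smooth projective toric varieties. No others can occur, because a Hilbert scheme, which is defined over $\mathbb Z$, maps smoothly to each such space near the origin. Dimension three is optimal by [I]. The last assertion contrasts with the isolated $\mathbb Q$-Gorenstein case, where the base spaces are quite restricted [Al, Pe].

**Corollary 2.** *Let $k=\overline{\mathbb F}_p$, let $\Lambda$ be its ring of Witt vectors, and let $j\ge1$. There is a smooth projective family of threefolds over $\mathbb A^1_k$ with toric central fibre whose other closed fibres lift to $\Lambda/p^j$, but to no Artin local $\Lambda$-algebra in which $p^j\ne0$.*

The next theorem concerns the origin itself and involves no smooth factors. Take finitely many variables $x_\lambda$ and give each a *type* $(i,j)$ with $0\le i<j\le n$. A *path monomial of type $(i,j)$* is a product of at least two variables of types $(i,i_1),(i_1,i_2),\dots,(i_s,j)$.

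**Theorem B.** *Let $k$ be an algebraically closed field. Let each of $f_1,\dots,f_r$ be an integer combination of path monomials of a single type. Then $k[[x_\lambda]]/(f_1,\dots,f_r)$ is the hull of the deformation functor of a smooth projective toric variety over $k$.*

Variables of types $(0,1),\dots,(n-1,n)$ give all systems of integral $n$-linear forms, for any $n\ge2$. For example, $k[[x_1,\dots,x_n]]/(x_1\cdots x_n)$ occurs. So the first obstruction can have any order, where [IR] reached order three.

**Theorem C.** *The conclusion of Corollary 1 on singularity types also holds within the class of smooth projective toric varieties of Picard number four. Projectivized split bundles over $\mathbb P^1\times\mathbb P^1\times\mathbb P^4$ suffice.*

We do not classify all germs that occur at the origin, and we leave Picard number three open.

**Idea of the proof of Theorem A.** As in [V], a configuration of points and lines gives a rational surface $S$ with a smooth curve $C$, and the pair has arbitrarily bad deformations. The curve does not stay smooth when $S$ degenerates to a toric surface. We therefore replace it by a class $e\in H^1(S,L)$ that survives exactly when $C$ does, and that can be scaled to zero.

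This class defines a $\mathbb P^1$-bundle over $S$ with a section. A deformation of the bundle may lose the section, and with it the class $e$. We prevent this by blow-ups and flops that kill the cohomology of the section's normal bundle. These operations remain well defined in the toric limit.

## 2. Conventions

Let $k$ be algebraically closed. Let $\Lambda$ be $k$ in characteristic zero and the Witt ring of $k$ otherwise. In §§3–5, deformations are taken over Artin local $\Lambda$-algebras with residue field $k$. A family over $W$ is *versal* at $w\in W(k)$ if the completion of $W_\Lambda$ at $w$ maps smoothly to the deformation functor of the fibre. Projective bundles parametrize lines, and we often write line bundles additively.

We use three standard facts.

**(D1)** A locally trivial deformation problem is governed by the cohomology of its sheaf, or Čech complex, of infinitesimal automorphisms. A morphism of such problems that is bijective on $H^1$ and injective on $H^2$ is smooth and bijective on tangent spaces. If it is also bijective on $H^0$, it is an equivalence.

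**(D2)** If $f:X\to S$ satisfies $Rf_*\mathcal O_X=\mathcal O_S$, every deformation $X_A$ maps to the deformation $(S,f_*\mathcal O_{X_A})$ of $S$, compatibly with base change (Burns–Wahl; see [LS, Prop. 2.1]).

**(D3)** If $g:\tilde X\to X$ is the blow-up of a smooth variety along a smooth centre $C$ of codimension at least two, then
$$Rg_*T_{\tilde X}=\ker(T_X\to N_{C/X}).$$
Indeed, the cokernel of $T_{\tilde X}\hookrightarrow g^*T_X$ is the tautological quotient bundle on $\mathbb P(N_{C/X})$. By (D1), blowing up is an equivalence between deformations of $(X,C)$ and of $\tilde X$.

## 3. A versal family of threefolds

Fix positive integers $n,m,d$. We construct a family with properties (1) and (2) of Theorem A. The integers will be chosen in §4.

### 3.1. The surfaces

Let $\mathbb F_1$ be the blow-up of $\mathbb P^2\supset\mathbb A^2_{x,y}$ at the common point of the vertical lines. Write $\Gamma$ for the exceptional curve, $F$ for the fibre class of the ruling $x$, and $H=\Gamma+F$ for the class of a line.

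Put $B=\operatorname{Spec}\mathbb Z[a_1,b_1,\dots,a_n,b_n]$ and $y_0=y$. Starting from $\mathbb F_1\times B$, perform $n$ blow-ups. At step $i$, blow up the section $p_i=(a_i,b_i)$ of the affine chart with coordinates $(x,y_{i-1})$. Then pass to the chart with coordinates $(x,y_i)$, where
$$y_i=\frac{y_{i-1}-b_i}{x-a_i}.$$
The result is a smooth projective family of surfaces $\mathcal S\to B$. Let $E_i$ be the total transform of the $i$-th exceptional divisor.

The fibres over the origin of $B$ are toric. By Newton interpolation, the open set $B^\circ$ where the $a_i$ are distinct is the space of $n$ points of $\mathbb A^2$ with distinct $x$-coordinates. Over $B^\circ$, the family $\mathcal S$ is the blow-up of $\mathbb F_1$ at these points.

There is a second sequence of contractions, defined over all of $B$:
$$\mathcal S=\mathcal S^{(0)}\to\mathcal S^{(1)}\to\dots\to\mathcal S^{(n)}. \tag{3.1}$$
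To construct it, let $R_1$ be the strict transform of the fibre $x=a_1$ under the first blow-up. It misses the chart $(x,y_1)$, so it remains a relative $(-1)$-curve on $\mathcal S$. Contracting it replaces $\mathbb F_1$ by its elementary transform at $p_1$, and leaves the blow-ups at $p_2,\dots,p_n$ intact. Now repeat.

Each map $\mathcal S^{(i-1)}\to\mathcal S^{(i)}$ is the blow-up of a section. Its exceptional curve $R_i$ pulls back to the class $F-E_i$ on $\mathcal S$. The last surface $\mathcal S^{(n)}$ is a $\mathbb P^1$-bundle over $\mathbb P^1_B$ with fibre class $F$.

### 3.2. The cone

Set
$$D=dH-m\sum E_i,\qquad L=K_{\mathcal S/B}-D=-(d+3)H+\Gamma+(m+1)\sum E_i .$$
Since $L\cdot F<0$, we have $H^2(D)=H^0(L)^*=0$ on every fibre. Thus $R\Gamma(\mathcal S,D)$ is a complex of finite projective modules in degrees $0$ and $1$. Put
$$M=H^1(\mathcal S,D),\qquad W=\operatorname{Spec}\operatorname{Sym}_{\mathcal O(B)}M .$$
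Relative duality gives $H^1(\mathcal S_A,L)=\operatorname{Hom}_{\mathcal O(B)}(M,A)$ for every $\mathcal O(B)$-algebra $A$. Therefore
$$W(A)=\{(b,e): b\in B(A),\ e\in H^1(\mathcal S_b,L)\}.$$

The universal class defines an extension $0\to L\to\mathcal E\to\mathcal O\to0$ on $\mathcal S_W$. Let $\mathcal P=\mathbb P(\mathcal E)$. It has the section $\Sigma=\mathbb P(L)$, with normal bundle $-L$.

The action $(x,y)\mapsto(tx,t^ny)$ lifts to $\mathcal S\to B$, with positive weights $1$ on $a_i$ and $n+1-i$ on $b_i$. It makes $M$ a finitely generated graded module. Shift this grading so that $M$ lies in positive degrees. The shift only rescales $e$, which does not change the pair $(\mathcal P,\Sigma)$.

Now $W$ is a cone, and the pairs along each orbit are isomorphic. Over the vertex we get the toric variety $\mathbb P(L\oplus\mathcal O)$ with an invariant section.

**Lemma 3.1.** *The family of pairs $(\mathcal P,\Sigma)\to W$ is versal at every geometric point.*

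*Proof.* Let $A'\to A$ be a surjection of Artin rings and let $(b,e)\in W(A)$. Let $(P',\Sigma')$ extend the corresponding pair to $A'$.

By (D2), $P'$ maps to an extension $S'$ of $\mathcal S_b$. By (D3), $S'$ is an iterated blow-up of an extension of $(\mathbb F_1)_A$, along sections extending the given ones. Since $H^1(T_{\mathbb F_1})=0$, that extension is trivial, compatibly with the trivialization over $A$. The sections lie in the prescribed open charts. Hence $S'=\mathcal S_{b'}$ for a lift $b'$ of $b$.

The map $\pi:P'\to S'$ is a smooth $\mathbb P^1$-fibration with section $\Sigma'$, because this holds on the closed fibre. So the pair comes from the extension dual to
$$0\to\mathcal O\to\pi_*\mathcal O(\Sigma')\to N_{\Sigma'}\to0 .$$
Line bundles lift uniquely, because $H^1(\mathcal O)=0$ on the closed fibre. Thus the identification of $N_\Sigma$ with $-L$ over $A$ extends to $A'$. The class of the dual extension is the required lift of $e$. ∎

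### 3.3. Two operations

Let $T$ be a noetherian affine scheme and $S\to T$ a smooth projective family of surfaces. A *pair over $S$* consists of a smooth projective family of threefolds $X\to T$, a $T$-morphism $X\to S$, and a section $\Sigma\subset X$ of this morphism. We identify $\Sigma$ with $S$ and write $N$ for its normal bundle.

The first operation blows up $X$ along a relative $(-1)$-curve $R\subset\Sigma$. With the strict transform $\tilde\Sigma$, this gives a pair $(\tilde X,\tilde\Sigma)$ over $S$ with normal bundle $N-R$.

The second operation is the Atiyah flop. We need it in families, together with projectivity.

**Lemma 3.2.** *Let $\tau:S\to\bar S$ be the blow-up of a section $p$ of a smooth projective family of surfaces, with exceptional curve $R$. Let $(X,\Sigma)$ be a pair over $S$ with $N\cdot R=-1$, and let $\tilde X=\operatorname{Bl}_RX$.*

*Then there is a pair $(X^+,\Sigma^+)$ over $\bar S$ such that $\tilde X=\operatorname{Bl}_{R^+}X^+$. Here $R^+$ is a family of smooth rational curves with normal bundle $\mathcal O(-1)^2$, transverse to $\Sigma^+$. The preimage of $\Sigma^+$ is $\tilde\Sigma$, and $\tau^*N^+=N-R$.*

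*Proof.* On fibres, $N_{R/X}$ is an extension of $\mathcal O(-1)$ by $\mathcal O(-1)$, so it is $\mathcal O(-1)^2$. The exceptional divisor is therefore $Q=R\times_TR^+$ for a $\mathbb P^1$-bundle $R^+\to T$. Record line bundles on $Q$ by their degrees along $R$ and $R^+$. Then $Q|_Q=(-1,-1)$ and $\tilde\Sigma|_Q=(0,1)$.

Let $f:\tilde X\to\bar S$ be the projection. Let $G$ be the pullback of a very ample bundle on $X$, chosen so that $R^1f_*G=0$. Put $c=G\cdot R>0$ and
$$G'=G+(c+1)\tilde\Sigma+cQ .$$
Pass from $G$ to $G'$ by adding first the copies of $\tilde\Sigma$ and then the copies of $Q$, one at a time. The successive quotients are line bundles on $\tilde\Sigma$ of degree $c$ on $R$, followed by line bundles on $Q$ of degrees $(c-j,c+1-j)$ for $1\le j\le c$. So $R^1f_*$ vanishes at every stage.

It follows that $f_*G'\to f_*(G'|_Q)$ is onto. Away from $p$, the map $f_*G'\to f_*(G'|_{\tilde\Sigma})$ is also onto. Outside $Q\cup\tilde\Sigma$ we have the sections of $G$. Hence $G'$ is $f$-generated.

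Let $g:\tilde X\to X^+$ be the Stein factorization of the resulting morphism. Then $X^+$ is projective over $\bar S$. A curve in a fibre of $f$ that is not contained in $Q$ is not contained in $\tilde\Sigma$ either, so $G'$ is positive on it. On the other hand $G'|_Q=(0,1)$. Thus $g$ is an isomorphism away from $Q$. On $Q$ it is the projection $q:Q\to R^+$ followed by a closed embedding.

Now argue as in Castelnuovo's criterion [H, V.5.7]. For $j\ge0$,
$$R^1q_*\mathcal O_Q(-jQ)=0,\qquad q_*\mathcal O_Q(-jQ)=\operatorname{Sym}^jq_*\mathcal O_Q(-Q),$$
and $q_*\mathcal O_Q(-Q)$ is fibrewise $\mathcal O(1)^2$. The theorem on formal functions and the smoothness of $R^+$ show that the completion of $X^+$ along $R^+$ is locally $\mathcal O_{R^+}[[s,t]]$, where $s,t$ generate the ideal of $Q$. So $X^+$ is smooth over $T$, the map $g$ is the blow-up of $R^+$, and the normal bundle is as stated.

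The map $\tilde\Sigma\to X^+$ contracts $R$, so it factors through a section $\Sigma^+$ of $X^+\to\bar S$. The curve $R^+$ lies over $p$, so it is transverse to this section. The remaining claims follow. ∎

The map $g$ is determined by the curves it contracts. As a blow-up along a smooth centre, it commutes with base change. If $(X,\Sigma,R)$ is toric, the torus action descends from $\tilde X$, so $(X^+,\Sigma^+)$ is toric.

**Lemma 3.3.** *Both operations preserve versality of a family of pairs.*

*Proof.* Let $X$ be a smooth projective threefold over $k$, let $\Sigma\subset X$ be a smooth surface, and let $C\subset X$ be a smooth rational curve. Suppose that either

- (a) $C\subset\Sigma$ and $N_{C/\Sigma}=\mathcal O(-1)$, or
- (b) $C$ is transverse to $\Sigma$ and $N_{C/X}=\mathcal O(-1)^2$.

These normal bundles have no cohomology. So $C$ extends uniquely to any deformation of $(X,\Sigma)$, inside $\Sigma$ in case (a). It suffices to show that the blow-up $g$ along $C$ induces an equivalence $\operatorname{Def}(X,\Sigma,C)\to\operatorname{Def}(\tilde X,\tilde\Sigma)$.

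Apply $Rg_*$ to
$$0\to T_{\tilde X}(-\log\tilde\Sigma)\to T_{\tilde X}\to N_{\tilde\Sigma}\to0 .$$
By (D3), the middle term gives the sheaf of vector fields tangent to $C$. The last term gives $N_\Sigma(-C)$ in case (a) and $N_\Sigma$ in case (b).

The map between them is onto. In case (a), take local coordinates with $\Sigma=\{z=0\}$ and $C=\{y=z=0\}$, and use $y\partial_z$. In case (b), take $\Sigma=\{z=0\}$ and $C=\{x=y=0\}$, and use $\partial_z$.

Hence $Rg_*T_{\tilde X}(-\log\tilde\Sigma)$ is the sheaf of vector fields tangent to both $C$ and $\Sigma$. Now apply (D1). ∎

### 3.4. Making the section persist

Start with $(\mathcal P,\Sigma)$ over $\mathcal S_W$. Blow up the curve $\Gamma$ in the section $d+3$ times in succession. The normal bundle becomes
$$N=-L-(d+3)\Gamma=(d+3)F-\Gamma-(m+1)\sum E_i .$$
Thus $N\cdot F=-1$ and $N\cdot(F-E_i)=-m-2$.

Next follow the sequence (3.1). For $i=1,\dots,n$ in turn, blow up the curve $R_i$ in the section $m+1$ times. This makes $N\cdot R_i=-1$. Then apply Lemma 3.2 to obtain a pair over $\mathcal S^{(i)}_W$.

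The classes $F-E_i$ are orthogonal to each other and to $F$. So step $i$ changes neither $N\cdot F$ nor the degrees needed at later steps. Call the final pair $(\mathcal X,\Sigma)$.

**Proposition 3.4.** *The family $\mathcal X\to W$ has properties (1) and (2) of Theorem A.*

*Proof.* Property (2) holds for $(\mathcal P,\Sigma)$. Each step preserves it, because the centres are $\mathbb G_m$-invariant, and torus-invariant over the vertex.

The family of pairs $(\mathcal X,\Sigma)$ is everywhere versal by Lemmas 3.1 and 3.3. In each fibre, $\Sigma$ is now a $\mathbb P^1$-bundle over $\mathbb P^1$, and $N$ has degree $-1$ on its rulings. So $H^i(\Sigma,N)=0$ for all $i$. Therefore $\Sigma$ extends uniquely to every deformation of the threefold, and forgetting it is an equivalence. This proves (1). ∎

## 4. The singularities of $W$

An *incidence scheme* over $\mathbb Z$ parametrizes finitely many distinct marked points and distinct marked lines in $\mathbb P^2$, subject to these conditions:

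- the first four points are the standard frame;
- for each point and each line, incidence or non-incidence is prescribed;
- any two marked lines meet at a marked point;
- each marked line contains at least three marked points.

We use Mnëv–Sturmfels universality in the form proved by Lee and Vakil [LV, main theorem and §2.1]: *for every $(Y,y)$ of finite type over $\mathbb Z$, some open subscheme $I_0$ of an incidence scheme has a smooth morphism to $Y$ whose image contains $y$.*

Fix such an $I_0$, with marked lines $\ell_1,\dots,\ell_r$, where $r\ge1$. Let $n_0$ be the number of marked points on no marked line. Put $m=2r$ and let $\nu$ be a large integer.

Add new marked points, each moving freely on one line, until every line carries exactly $\nu$ points. Let $n$ be the total number of points, and put
$$d=m\nu-2 .$$
Allow the whole configuration to move under $\mathrm{PGL}_3$. Keep the open set where all points lie in $\mathbb A^2$ and have distinct $x$-coordinates. The resulting scheme $I$ is smooth and surjective over $I_0$. The points determine the lines, so $I$ is a locally closed subscheme of $B^\circ$.

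On $\mathcal S_I$, the strict transforms $C_j$ of the lines are disjoint, of class $H-\sum_{p_i\in\ell_j}E_i$. Put $C=\sum C_j$. Since $D\cdot C_j=-2$, adjunction gives
$$(L+C)\cdot C_j=0. \tag{4.1}$$

**Lemma 4.1.** *For $\nu$ large, on every geometric fibre of $\mathcal S_I\to I$ we have*
$$H^0(L+C)=H^1(L+C)=H^1(L+2C)=0 .$$

*Proof.* The first group vanishes because $(L+C)\cdot F=r-d-2<0$.

Let $\varepsilon\in\{1,2\}$, and let $r_i$ be the number of marked lines through $p_i$. By Serre duality, $H^1(L+\varepsilon C)$ is dual to $H^1(\mathbb P^2,\mathcal J(d-\varepsilon r))$. Here $\mathcal J$ is the ideal of the fat points $p_i$ with multiplicities $m_i=m-\varepsilon r_i\ge0$.

For a line $\ell$, let $\mathcal J'$ be obtained by lowering each positive multiplicity on $\ell$ by one. There is an exact sequence
$$0\to\mathcal J'(t-1)\to\mathcal J(t)\to\mathcal O_\ell\Big(t-\sum_{p_i\in\ell}m_i\Big)\to0 .$$
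Through each of the $n_0$ isolated points, choose a line containing no other marked point. Apply the sequence $m$ times to each of these lines and to each marked line. This removes all the multiplicities.

Throughout this process,
$$t\ge m\nu-2-2r-m(r+n_0),\qquad \sum_{p_i\in\ell}m_i\le\max\{(m-1)\nu,\,m\}.$$
So for large $\nu$ every quotient has non-negative degree. The claim follows from $H^1(\mathbb P^2,\mathcal O(t))=0$. ∎

Fix such a $\nu$. Consider the sequence $0\to L\to L(C)\to L(C)|_C\to0$. By the lemma and base change, for every $A$-point of $I$ its connecting map is an isomorphism
$$\partial:H^0(C_A,L(C)|_C)\xrightarrow{\ \sim\ }H^1(\mathcal S_A,L).$$
By (4.1), $W\times_BI$ is therefore the total space of a sum of $r$ line bundles on $I$. Let $W^\circ\subset W\times_BI$ be the locus where $e=\partial s$ with $s$ nowhere zero. It is a $\mathbb G_m^r$-torsor over $I$, and it is locally closed in $W$.

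**Proposition 4.2.** *$W^\circ$ is an open subscheme of $W$.*

*Proof.* Let $w\in W^\circ$, and let $S$ be the surface over its residue field. By Krull's intersection theorem, it suffices to show that each $\operatorname{Spec}\mathcal O_{W,w}/\mathfrak m_w^j$ lies in $W^\circ$.

By induction, we may consider a surjection of Artin local rings $A'\to A$ whose kernel $J$ is killed by the maximal ideal, and a point $(b',e')\in W(A')$ whose reduction $(b,\partial s)$ lies in $W^\circ(A)$. We must show that $b'\in I(A')$.

Since $s$ is nowhere zero, on a sufficiently fine affine cover it lifts to local generators $\sigma_\alpha/f_\alpha$ of $L(C_A)$. Here $\sigma_\alpha$ generates $L$ and $f_\alpha$ is an equation of $C_A$. The class $\partial s$ is represented by the regular cocycle $\sigma_\alpha/f_\alpha-\sigma_\beta/f_\beta$. After adjusting by a coboundary, $e'$ is represented by a cocycle $e'_{\alpha\beta}$ lifting this one.

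Choose lifts $\sigma'_\alpha$ and $f'_\alpha$ over $A'$, and put
$$\theta_{\alpha\beta}=\frac{\sigma'_\alpha}{f'_\alpha}-\frac{\sigma'_\beta}{f'_\beta}-e'_{\alpha\beta}.$$
The product $f'_\alpha f'_\beta\theta_{\alpha\beta}$ is regular and vanishes modulo $J$. So $\theta$ is a cocycle with values in $J\otimes L(2C)$ on $S$. By Lemma 4.1 it is a coboundary:
$$\theta_{\alpha\beta}=\frac{h_\alpha\sigma_\alpha}{f_\alpha^2}-\frac{h_\beta\sigma_\beta}{f_\beta^2},\qquad h_\alpha\in J\otimes\mathcal O_S .$$
Put $f''_\alpha=f'_\alpha+h_\alpha$. Since $J^2=0$, we obtain
$$\frac{\sigma'_\alpha}{f''_\alpha}-\frac{\sigma'_\beta}{f''_\beta}=e'_{\alpha\beta}.$$

The right side is regular, and $\sigma'_\beta$ is a generator. Multiplying by $f''_\alpha$ shows that $f''_\alpha/f''_\beta$ is regular. By symmetry it is a unit. Thus the $f''_\alpha$ define a relative Cartier divisor over $A'$ extending $C_A$.

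Line bundles lift uniquely, so the $j$-th component of this divisor has class $H-\sum_{p_i\in\ell_j}E_i$. It is therefore given by a linear form over $A'$ vanishing at the required points. All the prescribed incidences hold over $A'$, and the remaining conditions defining $I$ are open. Hence $b'\in I(A')$. ∎

The composite $W^\circ\to I\to I_0\to Y$ is smooth, and its image contains $y$. Together with Proposition 3.4, this proves **Theorem A**. ∎

## 5. Proofs of the corollaries

*Proof of Corollary 1.* Apply Theorem A to the scheme point underlying $y$, and choose $w\in W^\circ(\mathbb C)$ over $y$. The points $t\cdot w$ all have the required singularity type, and they tend to the vertex as $t\to0$.

Let $X$ be the complex fibre over the vertex. By versality, the germ $(W_{\mathbb C},0)$ is formally the product of the Kuranishi space of $X$ and a smooth germ. By Artin approximation [Ar], it is such a product analytically. This proves the claim in dimension three. By (D1) and the Künneth formula, $X\times\mathbb P^q$ has the same Kuranishi space, which gives all higher dimensions.

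For the last assertion, embed $X$ by a sufficiently ample complete linear system. The embedding is projectively normal. By Serre vanishing and duality, $H^1(\mathcal O_X(j))=H^1(T_X(j))=0$ for $j\ne0$. Under these hypotheses, Schlessinger's theorem [S, Thm. 2] says that the versal base of the affine cone over $X$ has the singularity type of the Hilbert scheme at $[X]$.

The Hilbert scheme maps smoothly to $\operatorname{Def}(X)$, since $H^2(\mathcal O_X)=H^1(\mathcal O_X(1))=0$. So the two base spaces agree near their origins up to smooth factors. The cone over $X$ is an isolated toric singularity of dimension four. ∎

*Proof of Corollary 2.* Take $Y=\operatorname{Spec}\mathbb Z/p^j$ and $w\in W^\circ(k)$. Then $\mathcal X_w$ has a versal deformation over a power series ring over $\Lambda/p^j$. The orbit map of $w$ extends to $\mathbb A^1_k\to W$, sending $0$ to the vertex. Pull back $\mathcal X$ along it. ∎

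## 6. Prescribing the hull exactly

From now on, deformations are over Artin $k$-algebras.

Let $Z$ be a smooth projective toric variety with $H^1(T_Z)=0$, and let $E$ be a sum of line bundles on $Z$. Let $\mathfrak u$ be a direct summand of the Čech complex of $\mathcal End\,E$ for the toric affine cover, given on each chart and overlap by an algebra of strictly triangular matrices. Let $F_{\mathfrak u}(A)$ be the set of multiplicative Čech $1$-cocycles with values in $1+\mathfrak u\otimes\mathfrak m_A$, modulo the action of $0$-cochains.

**Lemma 6.1.** *If $H^1(\mathfrak u)=H^1(\mathcal End\,E)$, then $F_{\mathfrak u}\to\operatorname{Def}(\mathbb P(E))$ is smooth and bijective on tangent spaces.*

*Proof.* Let $\pi:X=\mathbb P(E)\to Z$. We have $R\pi_*T_{X/Z}=\mathcal End\,E/\mathcal O$, and $H^i(\mathcal O_Z)=0$ for $i>0$. In particular, every vector field on $Z$ lifts to each summand of $E$, and hence to $X$.

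The relative tangent sequence and $H^1(T_Z)=0$ now show that $H^i(\mathcal End\,E)\to H^i(T_X)$ is bijective for $i=1$ and injective for $i=2$. The same holds for $H^i(\mathfrak u)\to H^i(\mathcal End\,E)$. Apply (D1). ∎

We prove Theorem B in three steps. Imposing incidence conditions through the cones of a fan is an idea from Payne's work on toric vector bundles [Pa].

### Step 1. Equations as coset conditions

Let $U$ be the group of upper unitriangular matrices with indices $0,\dots,n$. Write $U_{ij}=\{e_{ij}(t)\}$ for its root subgroups. For $a\in\mathbb Z^{n+1}$ put
$$U^a=\{g\in U: g_{ij}=0\text{ whenever }a_i<a_j\}.$$
A *system* is a finite set of unknowns in $U$, together with finitely many conditions $h\in gU^a$ between two unknowns. One distinguished unknown is normalized to be $1$.

We claim that $\operatorname{Spec}k[x_\lambda]/(f_1,\dots,f_r)$ is the solution scheme of a system.

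Let $\preceq$ be a partial order contained in the usual order. The group $\{g\in U: g_{ij}=0\text{ unless }i\preceq j\}$ is the intersection of the groups $U^a$, where $a$ runs over the indicator vectors of the sets $\{i:i\preceq j\}$. So conditions may use any such group. For $i<j<l$, these include the trivial group, the root subgroups, $U_{ij}U_{il}$ and $U_{jl}U_{il}$.

For each variable of type $(i,j)$, introduce an unknown constrained to lie in $U_{ij}$.

Suppose that we already have unknowns $\mathbf x=e_{ij}(\xi)$, $\mathbf y=e_{jl}(\eta)$ and $\mathbf z=e_{il}(\zeta)$. Add four unknowns subject to
$$h_1\in\mathbf zU_{ij}\cap\mathbf xU_{il},\qquad h_2\in h_1U_{jl}\cap\mathbf yU_{ij}U_{il},$$
$$h_3\in h_2U_{ij}\cap U_{jl}U_{il},\qquad h_4\in h_3U_{jl}\cap U_{il}.$$
The three root subgroups form a Heisenberg group with centre $U_{il}$. Reducing modulo the centre shows that, over any ring, the unique solution is
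$$h_1=\mathbf{zx},\quad h_2=\mathbf{zxy},\quad h_3=\mathbf{zxyx}^{-1},\quad h_4=\mathbf{zxyx}^{-1}\mathbf y^{-1}=e_{il}(\zeta+\xi\eta).$$
Exchanging the roles of $(\mathbf x,U_{ij})$ and $(\mathbf y,U_{jl})$ gives $e_{il}(\zeta-\xi\eta)$.

By repeating this construction, for each $f_s$ of type $(i,l)$ we obtain an unknown equal to $e_{il}(f_s)$. No free parameters are introduced. Requiring these unknowns to equal $1$ proves the claim.

### Step 2. A rigid toric base

Form a graph $\Delta$ with vertex set $V$, and attach a vector $a(v)\in\mathbb Z^{n+1}$ to each vertex, as follows.

- Each unknown gives a vertex with $a(v)=(0,1,\dots,n)$. Thus $U^{a(v)}=1$.
- Each condition $h\in gU^a$ gives a vertex with $a(v)=a$, joined to $g$ and $h$.
- One further vertex $*$ is joined to all the others and has $a(*)=(n,\dots,1,0)$. Thus $U^{a(*)}=U$.

We may assume $|V|\ge3$. Start with the fan of $(\mathbb P^1)^V$, whose rays are $\pm\epsilon_v$. Star-subdivide at $\sum_v\epsilon_v$, and then at $\epsilon_v+\epsilon_{v'}$ for each non-edge $vv'$ of $\Delta$. Identify $v$ with the ray $\epsilon_v$, and call all other rays *auxiliary*.

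In the GIT quotient presentation of this toric variety, replace each auxiliary Cox coordinate by three coordinates of the same degree. This is the simplicial wedge construction; see [E]. Semistability and stabilizers depend only on the set of degrees of the non-zero coordinates. So the new quotient $Z$ is again a smooth projective toric variety.

A set of rays of $Z$ spans a cone exactly when the old rays all of whose copies belong to the set span a cone. Consequently:

- two rays in $V$ span a cone exactly when they are adjacent in $\Delta$;
- each auxiliary ray spans a cone with every other ray.

For an invariant divisor $\sum c_\rho D_\rho$ and a character $u$, the weight $u$ part of its $H^1$ is $\tilde H^0$ of a graph [CLS, Thm. 9.1.3]. The vertices are the rays with $c_\rho+\rho(u)<0$, and the edges are the two-dimensional cones joining them. If this graph contains an auxiliary ray, it is connected. So a contributing weight satisfies
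$$\rho(u)\ge-c_\rho\quad\text{for all auxiliary }\rho. \tag{6.1}$$

Write $u_v$ for the value of $u$ on the ray $v$. The values of $u$ on the three copies of an old auxiliary ray $\sum t_v\epsilon_v$ add up to $\sum t_vu_v$.

Suppose that the divisor is supported on $V$. Then (6.1) gives $u_v\le0$ for all $v$, and $\sum u_v\ge0$. So all $u_v$ vanish. The auxiliary values are then non-negative with zero sums, so $u=0$. Thus *only the weight zero contributes*. In particular $H^1(D_v)=0$ for $v\in V$.

Suppose instead that the divisor is $D_\rho$ with $\rho$ auxiliary. Then at most one of the inequalities $u_v\le0$ and $\sum u_v\ge0$ is relaxed, and only by $1$. So at most one $u_v$ is negative, and $H^1(D_\rho)=0$.

The Euler sequence now gives $H^1(T_Z)=0$.

### Step 3. The bundle

Let $L_i=\sum_{v\in V}a(v)_iD_v$ and $E=\bigoplus_{i=0}^nL_i$. The variety $\mathbb P(E)$ is smooth, projective and toric.

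By Step 2, $H^1(\mathcal End\,E)$ has weight zero. Its diagonal entries vanish. For $i>j$, the graph computing $H^1(L_i-L_j)$ contains $*$, so this entry vanishes too. Thus Lemma 6.1 applies to the strictly upper triangular, weight zero part $\mathfrak u$.

On the chart of a cone $\sigma$, the corresponding group is
$$U^\sigma=\bigcap_{v\in\sigma\cap V}U^{a(v)}\subset U .$$
Below, all group elements are $A$-points reducing to the identity.

Any cocycle has the form $g_{\sigma\tau}=g_\sigma^{-1}g_\tau$, where the $g_\sigma\in U$ are unique up to a common left factor. The requirement $g_{\sigma\tau}\in U^{\sigma\cap\tau}$ says that the coset $g_\sigma U^{a(v)}$ is independent of the maximal cone $\sigma\ni v$. A $0$-cochain changes $g_\sigma$ within $g_\sigma U^\sigma$, which is the intersection of these cosets.

So an element of $F_{\mathfrak u}(A)$ is a choice of one coset of $U^{a(v)}$ for each $v$, up to common left multiplication, such that the cosets belonging to any one cone have a common element.

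A cone contains at most one unknown and at most one condition, and the vertex $*$ imposes nothing. The requirement is therefore that the coset of each condition contains its two unknowns. These are exactly the conditions of our system. Left multiplication normalizes the distinguished unknown to $1$.

Hence $F_{\mathfrak u}$ is pro-represented by $k[[x_\lambda]]/(f_1,\dots,f_r)$. By Lemma 6.1, this ring is the hull of $\operatorname{Def}(\mathbb P(E))$. This proves **Theorem B**. ∎

## 7. Picard number four

Work over $\mathbb C$. Vakil proved that the Hilbert scheme of surfaces in $\mathbb P^4$ satisfies Murphy's law [V, Thm. 1.1]. Choose a point $[\Theta]$ of it with the desired singularity type.

Let $P=\mathbb C[z_0,\dots,z_4]$. Choose $j$ so large that the ideal of $\Theta$ is $j$-regular. Its truncation in degrees $\ge j$ has a linear presentation
$$P(-j-1)^a\xrightarrow{\alpha_0}P(-j)^b\xrightarrow{\beta_0}P .$$
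Let $K$ be the cone of all pairs $(\alpha,\beta)$ of homogeneous matrices of these sizes and degrees with $\beta\alpha=0$.

**The germ $(K,(\alpha_0,\beta_0))$ is smooth over the Hilbert scheme.** An Artinian point of this germ lifts the generators of the truncated ideal together with all their relations. It therefore defines a flat deformation $\Theta_A$.

Let $\Theta_{A'}$ extend $\Theta_A$. By regularity, its truncated ideal is $A'$-flat and commutes with base change. So $\beta_A$ lifts to a system of generators $\beta_{A'}$ of that ideal. By flatness, $\ker\beta_{A'}\to\ker\beta_A$ is onto, so $\alpha_A$ lifts too. This proves smoothness.

**The vertex of $K$ is a toric deformation space.** On $Z=\mathbb P^1\times\mathbb P^1\times\mathbb P^4$ take $E=E_1\oplus E_2\oplus E_3$, where
$$E_1=\mathcal O^a,\qquad E_2=\mathcal O(-2,0,1)^b,\qquad E_3=\mathcal O(-2,-2,j+1).$$
By the Künneth formula, the only non-zero groups $\operatorname{Ext}^1(E_s,E_t)$ are $\operatorname{Ext}^1(E_1,E_2)$ and $\operatorname{Ext}^1(E_2,E_3)$. They are the spaces of matrices $\alpha$ and $\beta$. Their Yoneda product in $\operatorname{Ext}^2(E_1,E_3)=(P_{j+1})^a$ is $\pm\beta\alpha$.

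Apply Lemma 6.1 to the part $\mathfrak u$ formed by the blocks $\mathcal Hom(E_s,E_t)$ with $s<t$. A cocycle consists of two additive cocycles, with classes $\alpha$ and $\beta$, and a cochain trivializing their cup product. That cochain exists exactly when $\beta\alpha=0$. It is unique up to a coboundary, since $\operatorname{Ext}^1(E_1,E_3)=0$.

Thus the completion of $K$ at its vertex is the hull for the toric variety $\mathbb P(E)$, which has Picard number four. The points $(t\alpha_0,t\beta_0)$ have the desired singularity type and tend to the vertex. Artin approximation, as in §5, completes the proof of **Theorem C**. ∎
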